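\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}

\newcommand{\secref}[1]{Sect.~\ref{#1}}
\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BE}{\mathbb E}
\newcommand{\BP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
\newcommand{\CP}{\mathcal P}
\newcommand{\sV}{\mathsf V}
\newcommand{\sU}{\mathsf U}
\newcommand{\se}{\mathsf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ol}{\overline}

\begin{document}

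\title{Brownian motion on homogeneous spaces and the dual group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local limit theorem for Brownian motion on $X=G/H$, where $G$ is a connected reductive complex group and $H$ is any algebraic subgroup. The probability of lying in a fixed ball at time $t$ is asymptotic to a constant times $t^{-k/2}e^{-\lambda t}$, with $k$ an integer. We compute $k$ and $\lambda$ for a class of subgroups containing all reductive and all unipotent ones. The integer $k$ is the dimension of the dual group $\check G_X$. The computation rests on a duality inequality between Brownian motion on $X$ and Brownian motion in a Euclidean space.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $K$ be a maximal compact subgroup of a connected reductive complex group $G$, and let $g_t$ be Brownian motion on $G$. For large $t$, the probability that $g_t$ lies in a given ball has order
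$$t^{-\dim G/2}\,e^{-|\rho|^2t}.$$
This is visible in Gangolli's formula for the heat kernel~\cite{Ga}. Bougerol~\cite{Bo} showed that the power of $t$ is the same for a large class of random walks, and found it for all real semisimple groups. (See~\cite{AJ} for uniform heat kernel estimates, and~\cite{Ko} for certain finitely supported walks.)

The local limit problem for a homogeneous space $X=G/H$ asks for the corresponding asymptotics of the process $g_tx$, for $x\in X$. The general results known to us concern coarser questions. Bru\`ere~\cite{Br} gives a criterion for recurrence. Benoist and Kobayashi~\cite{BK1,BK4} decide when $L^2(X)$ is tempered, Benoist and Liang~\cite{BL} study the exponential decay rate of its matrix coefficients, and Maeda and Oshima~\cite{MO} decide when it is square integrable, for $H$ reductive. For spherical spaces there is a Plancherel theory~\cite{DKKS}, but a Borel subgroup has no open orbit in a typical $X$. We know of no local limit theorem for general $H$, and of no geometric interpretation of the power of $t$.

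\medskip

Our aim is to supply both. The interpretation involves the {\em dual group} $\check G_X$, which Knop and Schalke~\cite{KS} attach to any $G$-variety. It is a reductive group whose rank is the rank of $X$ and whose Weyl group is the little Weyl group $W_X$. Under a positivity condition on the weights of $X$, we find that the polynomial factor is
$$t^{-\dim\check G_X/2}.$$
For $X=G$, this is the classical exponent.

The reason is as follows. The ring $\BC[X]$ is filtered by highest weights. Its associated graded is the ring of functions on the horospherical contraction of $X$~\cite{Po}, where the Laplacian reduces to an operator with constant coefficients. The technique of comparing convolution on $X$ with convolution on the contraction appears, for perverse sheaves, in the work of Gaitsgory and Nadler~\cite{GN}. We make the comparison on functions built from squared norms of equivariant maps. On these, the difference of the two Laplacians has a sign, by the Casimir computation that underlies Kostant's equations for highest weight vectors. An interpolation in the manner of Slepian~\cite{Sl} then bounds the process on $X$, from both sides, by a Euclidean Brownian motion killed by exponential potentials. (For $X=G$, exponential functionals of this kind occur in~\cite{MY,BO,Ch}.)

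The potentials record the failure of $\BC[X]$ to be graded. By a theorem of Knop, they confine the Euclidean motion to a Weyl chamber of $W_X$. A Brownian motion confined to a chamber with $N$ reflections in rank $r$ returns with probability of order $t^{-(r+2N)/2}$, and $r+2N=\dim\check G_X$. No classification of subgroups enters the argument.

\subsection{Summary}

Let $H\subset G$ be an algebraic subgroup, not necessarily connected, and let $X=G/H$. Let $h_t$ be the heat kernel of $K\backslash G$, normalized as in \secref{sect heat}. For a function $\varphi$ on $X$, set
$$P_t\varphi(x)=\int_G\varphi(gx)\,h_t(g)\,dg.$$
When $\varphi$ is $K$-invariant, this is the expectation of $\varphi(g_tx)$.

\begin{thm}\label{thm limit}
There are a real number $\lambda\geq0$, an integer $k$, and for each $x\in X$ a Radon measure $\nu_x$ of full support, such that
$$\lim_{t\to\infty}t^{k/2}e^{\lambda t}P_t\varphi(x)=\int_X\varphi\,d\nu_x,\qquad\mbox{for all }\varphi\in C_c(X).$$
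\end{thm}

To describe $\lambda$ and $k$, let $\Gamma_X$ be the convex cone generated by the highest weights of $\BC[X]$, and let $\fa_X$ be its real span. We write $\rho$ for the half-sum of the positive roots of $G$, and $\rho_X$ for its orthogonal projection to $\fa_X$.

\begin{defn}
We call $X$ {\em balanced} if it is quasi-affine and $\rho_X$ lies in the interior of $\Gamma_X\subset\fa_X$.
\end{defn}

The following is our main theorem.

\begin{thm}\label{thm main}
If $X$ is balanced, then $\lambda=|\rho_X|^2$ and $k=\dim\check G_X$.
\end{thm}

Let $L$ be the standard Levi subgroup whose roots are those orthogonal to $\fa_X$, and let $\rho_L$ be the half-sum of its positive roots.

\begin{prop}\label{prop balanced}
In each of the following cases, $X$ is balanced and $\rho_X=\rho-\rho_L$.
\begin{enumerate}
\item $H$ is unipotent.
\item $H$ is reductive.
\item $X$ is the open orbit in an affine $G$-variety $\ol X$ with rational singularities, and the smooth locus of $\ol X$ carries a nonzero $G$-invariant regular form of top degree.
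\end{enumerate}
\end{prop}

The third case contains all nilpotent orbits, since their normalized closures have rational singularities~\cite{Hi,Pa} and boundary of codimension at least two. For example, if $H$ is the unipotent radical of a parabolic subgroup, then $k$ is the dimension of its Levi factor. If $X$ is the space of $n\times n$ matrices of rank $j$ and square zero, then $k=j^2$.

\medskip

Theorem~\ref{thm main} can also be used to compute. Little Weyl groups were determined by Losev~\cite{Lo} through a long case analysis. We obtain a uniform formula for their number of reflections, given the rank, in the following situation. Let $H$ be connected and reductive, and let $\fa_H$ be the real span of the cocharacters of a maximal torus of $H$. Set
$$\delta(a)=2\sum_{\beta>0}|\beta(a)|-\sum_{\alpha>0}|\alpha(a)|,\qquad a\in\fa_H,$$
where $\beta$ runs over the positive roots of $H$, and $\alpha$ over those of $G$. The inequality $\delta\leq0$ is the temperedness condition of~\cite{BK1}.

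\begin{cor}\label{cor formula}
If $\delta\leq0$, then
$$\dim\check G_X=\dim G-\max_F\bigl(\dim F+\#\{\alpha>0:\alpha|_F\neq0\}\bigr).$$
Here $F$ runs over those faces of the arrangement cut out in $\fa_H$ by the roots of $G$ on which $\delta$ vanishes identically.
\end{cor}

For $GL_{2n}/GL_n\times GL_n$, the maximum is attained on $\{(a,a)\}$. The formula gives $4n^2-n-(2n^2-2n)=\dim Sp_{2n}$, as it should.

\medskip

We do not determine $\lambda$ and $k$ when $X$ is not balanced. In particular, we do not know whether Theorem~\ref{thm main} holds for every unimodular $H$. Nor do we treat real groups, or walks other than Brownian motion.

\part{Main constructions}

This part sets up the comparison and reduces Theorem~\ref{thm main} to two estimates. In \secref{sect BM}, we fix the process. In \secref{sect dual}, we recall how $W_X$ is read from the multiplication in $\BC[X]$. In \secref{sect comparison}, we compare the two Laplacians. The estimates are stated in \secref{sect return}, and proved in Part~4.

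\section{Brownian motion}\label{sect BM}

\subsection{Notation}

Write $\mathfrak g=\mathfrak k\oplus\fp$ with $\fp=\sqrt{-1}\,\mathfrak k$, and fix a $K$-invariant inner product on $\fp$. Choose a maximal abelian subspace $\fa\subset\fp$. Let $T$ be the maximal torus with Lie algebra $\fa\oplus\sqrt{-1}\,\fa$, and let $B=TU$ be a Borel subgroup. We regard characters of $T$ as vectors in $\fa$, and write $\fa^+$ for the dominant chamber. The group $G$ acts on functions by $(gf)(x)=f(g^{-1}x)$.

The symbols $c$ and $C$ denote positive constants which may change from line to line. They may depend on $X$, the starting point and auxiliary choices, but never on $t$.

\subsection{The heat kernel}\label{sect heat}

Let $\xi_i$ be an orthonormal basis of $\fp$, and set
$$\Delta=\frac14\sum_i\bigl(\xi_i^2+(\sqrt{-1}\,\xi_i)^2\bigr).$$
Here an element $\xi\in\mathfrak g$ differentiates along the curves $s\mapsto\exp(s\xi)x$. Let $g_t$ be the diffusion on $G$ with generator $\Delta$, started at the identity. Then $x_t=g_tx$ is the diffusion on $X$ with generator $\Delta$, which is an elliptic operator there.

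The average of the law of $g_t$ over left translation by $K$ has a bi-invariant density $h_t$. By~\cite{Ga}, for $a\in\fa^+$, we have
\begin{equation}\label{eq heat}
h_t(e^a)=C\,t^{-\dim G/2}\,e^{-|\rho|^2t}\,e^{-|a|^2/t}\prod_{\alpha>0}\frac{\la\alpha,a\ra}{\sinh\la\alpha,a\ra}.
\end{equation}
In the coordinates $g=k_1e^ak_2$, Haar measure has density $\prod_{\alpha>0}\sinh^2\la\alpha,a\ra$.

\section{The dual group}\label{sect dual}

Assume for the rest of this part that $X$ is quasi-affine.

\subsection{Tails}

Let $\BC[X]_\mu$ be the isotypic component of highest weight $\mu$. A {\em tail} is a weight $\mu+\nu-\kappa$ such that the span of $\BC[X]_\mu\cdot\BC[X]_\nu$ has a nonzero component in $\BC[X]_\kappa$. Every tail lies in $\fa_X$ and is a sum of positive roots.

\begin{thm}[\cite{Kn96}, Theorem 1.3; \cite{Kn94}]\label{thm Knop}
The convex cone generated by the tails is generated by the simple roots of a root system in $\fa_X$. The Weyl group of this root system is the little Weyl group $W_X$. Its elements are restrictions of elements of the Weyl group of $G$.
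\end{thm}

In particular, $W_X$ acts on $\fa_X$ by isometries. Each simple root spans an extremal ray of the cone, so some positive multiple of it is a tail. Fix such multiples $\tau_1,\ldots,\tau_l$, one for each simple root. They are linearly independent.

\subsection{The chamber}

The cone
$$\CC=\{v\in\fa_X:\la\tau_i,v\ra>0\mbox{ for all }i\}$$
is a Weyl chamber for $W_X$. Let $r=\dim\fa_X$, and let $N$ be the number of reflections in $W_X$. The group $\check G_X$ of~\cite{KS} has rank $r$ and Weyl group $W_X$. All that we use about it is that its dimension is
$$d=r+2N.$$

\section{Comparison}\label{sect comparison}

\subsection{Hermitian squares}

Let $\CP_\mu$ be the set of functions $R=|F|^2$, where $F:X\to V$ is an equivariant morphism to a $G$-module with a $K$-invariant Hermitian norm, and $V^*$ is isotypic of highest weight $\mu$. The coordinates of $F$ lie in $\BC[X]_\mu$. Since $X$ is homogeneous, a nonzero element of $\CP_\mu$ is positive everywhere.

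Elements of $\fp$ act on $V$ by Hermitian operators. Hence $\Delta R=\la\sum\xi_i^2F,F\ra$, and the value of the Casimir operator gives
\begin{equation}\label{eq Casimir}
\Delta R=\mathsf c(\mu)R,\qquad\mathsf c(\mu)=\la\mu,\mu+2\rho\ra.
\end{equation}

For $R=|F|^2\in\CP_\mu$ and $R'=|F'|^2\in\CP_\nu$, decompose $F\otimes F'$ into isotypic components. These are orthogonal, so that
$$RR'=\sum_\kappa(RR')_\kappa,\qquad(RR')_\kappa\in\CP_\kappa.$$
If $(RR')_\kappa\neq0$, then $\mu+\nu-\kappa$ is a tail, and every tail arises in this way. Define
\begin{equation}\label{eq D}
D(R,R')=\frac12\sum_\kappa\bigl(\mathsf c(\mu+\nu)-\mathsf c(\kappa)\bigr)(RR')_\kappa.
\end{equation}
The coefficient in parentheses is $\la\mu+\nu-\kappa,\mu+\nu+\kappa+2\rho\ra$. It is zero for $\kappa=\mu+\nu$, and positive for all other $\kappa$ that occur. Therefore
\begin{equation}\label{eq D bound}
0\leq D(R,R')\leq C\,RR',
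\end{equation}
with $C$ depending only on $\mu$ and $\nu$.

\subsection{The flat operator}

Let $\Delta_{\fa}$ be the Euclidean Laplacian of $\fa_X$, and set
$$\CL=\Delta_\fa-2\la\rho_X,\nabla\ra.$$
For $\mu\in\fa_X$, we have $\CL e^{-\la\mu,v\ra}=\mathsf c(\mu)e^{-\la\mu,v\ra}$.

Given nonzero $R_j\in\CP_{\mu_j}$, for $1\leq j\leq n$, consider the functions on $\fa_X\times X$
$$y_j(v,x)=e^{-\la\mu_j,v\ra}R_j(x),\qquad D_{jk}(v,x)=e^{-\la\mu_j+\mu_k,v\ra}D(R_j,R_k)(x).$$

\begin{prop}\label{prop identity}
For any smooth function $\Phi$ of $n$ variables, we have
$$(\CL-\Delta)\,\Phi(y)=\sum_{j,k}\partial_j\partial_k\Phi(y)\,D_{jk}.$$
Moreover, $|\CL\Phi(y)|$ and $|\Delta\Phi(y)|$ are bounded by a constant times
$$\sum_jy_j|\partial_j\Phi(y)|+\sum_{j,k}y_jy_k|\partial_j\partial_k\Phi(y)|.$$
\end{prop}

\begin{proof}
By \eqref{eq Casimir} and \eqref{eq D}, we have $\Delta(y_jy_k)=\mathsf c(\mu_j+\mu_k)y_jy_k-2D_{jk}$. Thus
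$$\tfrac12\bigl(\Delta(y_jy_k)-y_j\Delta y_k-y_k\Delta y_j\bigr)=\la\mu_j,\mu_k\ra y_jy_k-D_{jk}.$$
The chain rule now gives
$$\Delta\Phi(y)=\sum_j\mathsf c(\mu_j)\,y_j\,\partial_j\Phi+\sum_{j,k}\bigl(\la\mu_j,\mu_k\ra y_jy_k-D_{jk}\bigr)\,\partial_j\partial_k\Phi.$$
The chain rule for $\CL$ gives the same expression without the terms $D_{jk}$. The bounds follow from \eqref{eq D bound}.
\end{proof}

We write $v_t$ for the diffusion on $\fa_X$ with generator $\CL$, and $w_t$ for the one with generator $\Delta_\fa$. Suppose that both start at $v$. By the Cameron--Martin formula, for any nonnegative functional $\Psi$ of the path up to time $t$,
\begin{equation}\label{eq Girsanov}
\BE\,\Psi(v_\bullet)=e^{-|\rho_X|^2t}\,\BE\bigl[e^{-\la\rho_X,w_t-v\ra}\Psi(w_\bullet)\bigr].
\end{equation}

\subsection{Duality}

We pass from generators to processes by a standard interpolation.

\begin{lem}\label{lem duality}
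Let $\zeta_t$ be a non-exploding diffusion with generator $\CG$, independent of $g_t$. Let $f(\zeta,x)$ be a smooth function such that $f$, $\CG f$ and $\Delta f$ are bounded. If $\Delta f\leq\CG f$, then
$$\BE f(\zeta_0,x_t)\leq\BE f(\zeta_t,x).$$
If $\Delta f\geq\CG f$, then the opposite inequality holds.
\end{lem}

\begin{proof}
By Dynkin's formula, the function $(s,s')\mapsto\BE f(\zeta_s,x_{s'})$ has continuous partial derivatives $\BE\,\CG f(\zeta_s,x_{s'})$ and $\BE\,\Delta f(\zeta_s,x_{s'})$. It is therefore monotone along the segment $s+s'=t$, in the asserted direction.
\end{proof}

\section{Return probabilities}\label{sect return}

Suppose now that $X$ is balanced, and fix $x\in X$. We abbreviate
$$\se(t)=t^{-d/2}e^{-|\rho_X|^2t}.$$

\subsection{A choice of functions}\label{sect choice}

Choose nonzero functions $R_j\in\CP_{\mu_j}$, for $1\leq j\leq n$, with repetitions allowed, having the following two properties.

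\begin{enumerate}
\item The cone generated by the $\mu_j$ contains a neighborhood of $\rho_X$ in $\fa_X$.
\item For $1\leq i\leq l$, the product $R_{2i-1}R_{2i}$ has a nonzero component of weight
$\kappa_i=\mu_{2i-1}+\mu_{2i}-\tau_i$.
\end{enumerate}

The first can be arranged because $X$ is balanced, and the second because $\tau_i$ is a tail. Set $R=\sum_jR_j$.

\subsection{The two estimates}

The following will be proved in \secref{sect upper} and \secref{sect lower} respectively.

\begin{prop}\label{prop upper}
There are constants $A$ and $C$ such that, for all $b\geq1$ and $t\geq1$,
$$\BP\bigl(R(x_t)\leq b\bigr)\leq C\,b^A\,\se(t).$$
\end{prop}

\begin{prop}\label{prop lower}
There is a $K$-invariant compact set $\Omega\subset X$ such that $\BP(x_t\in\Omega)\geq c\,\se(t)$, for all $t\geq1$.
\end{prop}

\subsection{Proof of Theorem~\ref{thm main}}

Take a nonnegative $K$-invariant $\varphi\in C_c(X)$ which equals $1$ on $\Omega$. Since $R$ is bounded on its support, the two propositions give $c\,\se(t)\leq P_t\varphi(x)\leq C\,\se(t)$. Comparing with Theorem~\ref{thm limit}, we obtain $\lambda=|\rho_X|^2$ and $k=d$. \qed

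\part{Proofs--A}

Here we collect the arguments that make no use of the flat process. In \secref{sect limit}, we derive Theorem~\ref{thm limit} from resolution of singularities, by the method of Atiyah~\cite{At}. In \secref{sect balanced}, we prove Proposition~\ref{prop balanced}.

\section{Existence of the limit}\label{sect limit}

In this section, $H$ is an arbitrary algebraic subgroup.

\subsection{A Laplace integral}

Let $\gamma(y)=y/(1-e^{-2y})$. This is a positive continuous function on $\BR$, and $\gamma(y)\sim y$ as $y\to+\infty$. For $s\in\BR^n_+$, we write $e^{-s}\in[0,1]^n$ for the vector with coordinates $e^{-s_i}$.

\begin{lem}\label{lem Laplace}
Let $\ell:\BR^n\to\fa$ be a linear map taking $\BR^n_+$ into $\fa^+$, and let $m$ be a linear form on $\BR^n$. Let $u:[0,1]^n\to\fa$ and $\chi:[0,1]^n\to\BR_+$ be continuous, with $\chi(0)>0$. Put $a(s)=\ell(s)+u(e^{-s})$, and suppose that
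$$I(t)=\int_{\BR^n_+}\chi(e^{-s})\,e^{m(s)-|a(s)|^2/t}\prod_{\alpha>0}\gamma(\la\alpha,a(s)\ra)\,ds$$
is finite for some $t>0$. Then $I(t)\sim C\,t^{j/2}e^{bt}$ as $t\to\infty$, for some $C>0$, $b\geq0$ and integer $j$.
\end{lem}

\begin{proof}
If some nonzero $s\in\BR^n_+$ had $\ell(s)=0$ and $m(s)\geq0$, the integral over a tube in the direction $s$ would diverge. Hence $m-|\ell|^2$ tends to $-\infty$ on $\BR^n_+$, and attains its maximum there at some point $\sigma^0$. Let $\ell_0=\ell(\sigma^0)$, and let $m_0=m-2\la\ell_0,\ell\ra$ be the differential of $m-|\ell|^2$ at $\sigma^0$. The coefficients of $m_0$ are nonpositive, and $m_0(\sigma^0)=0$.

Let $J$ be the set of indices at which the coefficient of $m_0$ vanishes. Write $s=(s',s'')$, with $s'\in\BR^J_+$. Then $m_0(s)=m_0(s'')\leq-c|s''|$, and
\begin{equation}\label{eq square}
m(s)-|a|^2/t=t|\ell_0|^2+m_0(s'')-2\la\ell_0,u\ra-|a-t\ell_0|^2/t.
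\end{equation}
If $s'\in\BR_+^J$ and $\ell(s')=0$, then $m(s')=0$, and so $s'=0$. Thus $|\ell(s')|\geq c|s'|$ on $\BR^J_+$, and
$$S=\{\sigma\in\BR^J_+:\ell(\sigma)=\ell_0\}$$
is a nonempty compact polytope. We may move $\sigma^0$ into its relative interior. Let $J_1\subset J$ be the support of $\sigma^0$. Let $F\subset\BR^{J_1}$ be the linear space parallel to the affine hull of $S$, and let $F^\perp$ be its orthogonal complement in $\BR^J$. Substitute
$$s'=t\sigma+\sqrt t\,z,\qquad\sigma\in\sigma^0+F,\quad z\in F^\perp.$$
The Jacobian is a power of $\sqrt t$, and $a-t\ell_0=\sqrt t\,\ell(z)+\ell(s'')+u$.

On the domain of integration, $z$ lies in the cone
$$Z=\{z\in F^\perp:z_i\geq0\mbox{ for }i\in J\setminus J_1\},$$
and $|\sigma|\leq C(1+|z|)$ for $t\geq1$. If $z\in Z$ and $\ell(z)=0$, then $\sigma^0+\eps z\in S$ for small $\eps>0$, so that $z\in F\cap F^\perp=0$. Hence $|\ell(z)|\geq c|z|$ on $Z$. Apply the inequality $y^2\geq2\eps y-\eps^2$, with $\eps$ small, to the last term of \eqref{eq square}. We find that \eqref{eq square} is at most $t|\ell_0|^2+C-c|z|-c|s''|$, for $t\geq1$.

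As $t\to\infty$, the indicator function of the domain of $(\sigma,z)$ tends almost everywhere to that of $S\times Z$. For almost every $(\sigma,z)\in S\times Z$, all coordinates of $s'$ tend to infinity. So $\chi$ and $u$ tend to their values at $(0,e^{-s''})$.

It remains to treat the factors $\gamma(\la\alpha,a\ra)$. The form $\la\alpha,\ell\ra$ has nonnegative coefficients, and there are three cases.
\begin{enumerate}
\item If $\la\alpha,\ell_0\ra>0$, the factor divided by $t$ tends to $\la\alpha,\ell_0\ra$.
\item If $\la\alpha,\ell_0\ra=0$, the form vanishes on $\BR^{J_1}$. If it is nonzero on $\BR^J$, the factor divided by $\sqrt t$ tends to $\la\alpha,\ell(z)\ra$, which is positive for almost every $z\in Z$.
\item If the form vanishes on $\BR^J$, the factor itself has a positive limit.
\end{enumerate}
In each case, the normalized factor is at most $C(1+|z|+|s''|)$. Dominated convergence now applies, with $b=|\ell_0|^2$. The limiting integral is positive, because $\chi(0,e^{-s''})>0$ when all coordinates of $s''$ are large.
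\end{proof}

\subsection{Semialgebraic sets}

Embed $X$ equivariantly in the projective space of a representation, and embed the latter $K$-equivariantly in the real vector space of Hermitian operators. Call a subset $\Omega\subset X$ {\em tame} if it is $K$-invariant, semialgebraic and relatively compact, with nonempty interior.

\begin{prop}\label{prop tame}
For $\Omega$ tame and $x\in X$, we have $P_t\one_\Omega(x)\sim C\,t^{-k/2}e^{-\lambda t}$, with $C>0$. The integer $k$ and the number $\lambda\geq0$ are independent of $\Omega$ and $x$.
\end{prop}

\begin{proof}
Let $E\subset\fa^+\times K$ be the set of $(a,g)$ with $e^agx\in\Omega$. It has positive measure. Since $y\sinh y=\frac12\gamma(y)e^y(1-e^{-2y})^2$, formula \eqref{eq heat} gives
\begin{equation}\label{eq polar}
P_t\one_\Omega(x)=C\,t^{-\dim G/2}e^{-|\rho|^2t}\int_Ee^{-|a|^2/t}\prod_{\alpha>0}\gamma(\la\alpha,a\ra)\,|\omega|,
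\end{equation}
where
$$\omega=\prod_{\alpha>0}e^{\la\alpha,a\ra}(1-e^{-2\la\alpha,a\ra})^2\,da\,dg.$$
Use as coordinates on $\fa$ the functions $z_i=e^{\la\chi_i,a\ra}$, for a basis $\chi_i$ of the characters of $T$. They identify $E$ with a semialgebraic subset of the compact real algebraic manifold $\BP^1(\BR)^{\dim\fa}\times K$, on which $\omega$ is a rational form.

By Hironaka's theorem, there is a smooth compact birational modification of this manifold with the following property. Near each point there are analytic coordinates $y_1,\ldots,y_n$ in which each $z_i$, the density of $\omega$, and each function whose sign enters the definition of $E$, is a Laurent monomial times a unit. Cover the modification by finitely many open coordinate cubes $(-1,1)^n$, whose closures lie in such charts. Choose a continuous partition of unity whose members are positive exactly on these cubes.

In each cube, $E$ is a union of orthants up to a null set. On each of these, put $|y_i|=e^{-s_i}$. Then $a=\ell(s)+u(e^{-s})$ with $\ell$ linear and $u$ continuous on $[0,1]^n$. Since $a\in\fa^+$ and $u$ is bounded, $\ell$ takes $\BR^n_+$ into $\fa^+$. Thus the integral in \eqref{eq polar} is a finite nonempty sum of integrals as in Lemma~\ref{lem Laplace}. This proves the asymptotic formula, and $\lambda\geq0$ since $P_t\one_\Omega\leq1$.

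Finally, let $\Omega'$ and $x'$ be a second choice. The function $P_1\one_\Omega$ is continuous and positive, so it is bounded below on $\Omega'$. Together with the parabolic Harnack inequality, this gives
$$P_t\one_{\Omega'}(x')\leq C\,P_{t+1}\one_{\Omega'}(x)\leq C\,P_{t+2}\one_\Omega(x),\qquad t\geq1.$$
By symmetry, the two choices give the same $k$ and $\lambda$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm limit}}

Since $P_t\varphi$ depends only on the $K$-average of $\varphi$, we may assume that $\varphi$ is $K$-invariant. Choose a compact tame set $\Omega$ containing its support. On $\Omega$, the function $\varphi$ is a uniform limit of $K$-invariant polynomials. Hence it is a uniform limit of linear combinations of indicator functions of $K$-invariant semialgebraic subsets of $\Omega$. Each such subset is tame or null.

By Proposition~\ref{prop tame}, the limit in the theorem exists for these combinations, and $t^{k/2}e^{\lambda t}P_t\one_\Omega(x)$ is bounded for $t\geq1$. So the limit exists for $\varphi$. It is a positive functional, and thus a Radon measure. It has full support, since it is $K$-invariant and every nonempty $K$-invariant open set contains a compact tame set. \qed

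\section{Balanced spaces}\label{sect balanced}

We prove Proposition~\ref{prop balanced}.

\subsection{The first two cases}

If $H$ is unipotent, then $X$ is quasi-affine, and we may assume $H\subset U$. Then $\BC[X]\supset\BC[G/U]$ contains every dominant weight. So $\Gamma_X=\fa^+$, which contains $\rho$ in its interior, and $L=T$.

If $H$ is reductive, then $X$ is affine. Let $H^0$ be the identity component. The product of the $H/H^0$-translates of a highest weight vector in $\BC[G/H^0]$ is a highest weight vector in $\BC[X]$. So $G/H^0$ and $X$ have the same weight cone, and we may assume $H$ connected. Then $X$ is smooth and has an invariant volume form, and we are in the third case.

\subsection{The third case}

Let $\omega$ be the given form, and let
$$\pi:\ol X\to Y=\operatorname{Spec}\BC[\ol X]^U$$
be the natural map. The affine $T$-variety $Y$ has rational singularities, because $\ol X$ does (\cite{Po}; see also \cite[Appendix D]{Ti}). Every highest weight vector in $\BC[X]$ is a ratio of two in $\BC[\ol X]$. Hence the weights of $\BC[Y]$ span $\fa_X$. We will show that $\rho-\rho_L$ is interior to the cone which they generate. This suffices, since that cone lies in $\Gamma_X$ and $\rho_L$ is orthogonal to $\fa_X$.

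\subsubsection{Descent of the form}

Choose $f\in\BC[Y]$ whose weight is interior to that cone. The stabilizer of the line $\BC f$ is the standard parabolic subgroup $P=LU_P$. By the local structure theorem~\cite{BLV}, there is an $L$-stable subvariety $Z$ such that the action map $U_P\times Z\to\ol X_f$ is an isomorphism. The $L$-highest weights of $\BC[Z]$ lie in $\fa_X$, so $[L,L]$ acts trivially on $Z$. Hence $\pi$ identifies $Z$ with $Y_f$.

Following~\cite{Kn89}, contract $\omega$ with the vector fields of a basis of $\operatorname{Lie}U_P$. The result is $\pi^*\omega_Y$, for a nonzero rational form $\omega_Y$ of top degree on $Y$. It is a $T$-eigenvector of weight $2(\rho-\rho_L)$. Any subtorus acting trivially on $Y$ fixes $\omega_Y$, so $\rho-\rho_L\in\fa_X$.

We claim that $\omega_Y$ has no pole along any prime divisor $E\subset Y$. Since $\BC[Y]=\BC[\ol X]\cap\BC(Y)$, the valuations of the prime divisors of $\ol X$ restrict to a defining family for the Krull ring $\BC[Y]$. Such a family contains the valuation of $E$~\cite[Theorem 12.3]{Ma}. So some prime divisor $E'\subset\ol X$ dominates $E$. Choose coordinates $z_1,\ldots,z_m$ at the generic point of $E$, with $E=\{z_1=0\}$. The pullback of $d\log z_1\wedge dz_2\wedge\cdots\wedge dz_m$ has nonzero residue along $E'$. Thus a pole of $\omega_Y$ along $E$ would give a pole of $\pi^*\omega_Y$ along $E'$. But $\pi^*\omega_Y$ is regular on the smooth locus of $\ol X$.

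\subsubsection{Finiteness of volume}

Since $Y$ has rational singularities, $\omega_Y$ extends to a regular form on a resolution. Hence the measure $|\omega_Y|^2$ is finite on compact subsets of $Y$.

Choose generators $f_j$ of $\BC[Y]$, of weights $\nu_j$. Scale them so that the compact set $\Omega=\{|f_j|\leq1\mbox{ for all }j\}$ has nonempty interior. Let $v\in\fa_X$ be nonzero, with $\la\nu_j,v\ra\geq0$ for all $j$. At least one of these inequalities is strict. For $s\geq0$, we have
$$\exp(sv)\,\Omega\subset\{|f_j|\leq e^{-s\la\nu_j,v\ra}\mbox{ for all }j\}.$$
The measure of the right hand side tends to zero as $s\to\infty$. That of the left hand side is $e^{-4s\la\rho-\rho_L,v\ra}$ times the measure of $\Omega$. So $\la\rho-\rho_L,v\ra>0$ for every such $v$, which is what we had to show. \qed

\part{The flat model}

We now leave $X$ aside, and study Brownian motion in $\fa_X$ killed by an exponential potential. We need to know that such a potential has the same effect as the walls of $\CC$, up to constant factors.

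\section{Brownian motion in a chamber}

For $\eta>0$, set
$$\sV_\eta(v)=\sum_{i=1}^le^{-\eta\la\tau_i,v\ra},\qquad\sV=\sV_1.$$
Fix $\ol v\in\fa_X$ with $\la\tau_i,\ol v\ra=1$ for all $i$. When $l=0$, the two lemmas below are immediate from the Gaussian formula, so we assume $l\geq1$.

\subsection{Hard walls}

Let $p^\CC_t(v,w)$ be the transition density of $w_t$ killed on leaving $\CC$. Let $\varpi$ be the product of the $N$ positive roots of $W_X$. By the reflection principle~\cite{Gr}, $p_t^\CC$ is an alternating sum of Gaussians. Harish-Chandra's formula~\cite{HC} evaluates this sum as
$$p^\CC_t(v,w)=C\,t^{-d/2}\varpi(v)\varpi(w)\int_{K'}e^{-|v-\operatorname{Ad}(g)w|^2/4t}\,dg.$$
Here $K'$ is a compact connected group with Cartan subalgebra $\fa_X$ and Weyl group $W_X$, and the norm is extended invariantly to its Lie algebra. In particular,
\begin{equation}\label{eq hard}
c\,e^{-(|v|+|w|)^2/4t}\leq\frac{t^{d/2}\,p_t^\CC(v,w)}{\varpi(v)\varpi(w)}\leq C\,e^{-(|v|-|w|)^2/4t}.
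\end{equation}
Integrating in $w$, we obtain
\begin{equation}\label{eq survival}
\BP_v(w_s\in\CC\mbox{ for all }s\leq t)\leq C\,|v|^Nt^{-N/2}
\end{equation}
when $|v|\leq\sqrt t$. For $|v|>\sqrt t$, this inequality is trivial.

\subsection{Soft walls: the upper bound}

Let $q_t(v,w)$ be the Feynman--Kac kernel of $\Delta_\fa-\sV$.

\begin{lem}\label{lem soft upper}
For all $v,w\in\fa_X$ and $t\geq1$, we have
$$q_t(v,w)\leq C\,t^{-d/2}(1+|v|)^N(1+|w|)^N.$$
\end{lem}

\begin{proof}
Let $S_t(v)=\BE_v\exp(-\int_0^t\sV(w_s)\,ds)=\int q_t(v,w)\,dw$. The kernel $q_t$ is symmetric and at most $(4\pi t)^{-r/2}$. Cutting the time interval into three equal parts, we find
$$q_t(v,w)\leq C\,t^{-r/2}S_{t/3}(v)S_{t/3}(w).$$
So it suffices to prove that $S_t(v)\leq C(1+|v|)^Nt^{-N/2}$. Since $S_t\leq1$, we may assume $t\geq3$.

For an integer $j\geq1$, let $\theta_j$ be the first time at which $w_s$ lies outside $\CC-j\ol v$. It is almost surely finite. By \eqref{eq survival},
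\begin{equation}\label{eq theta}
\BP_v(\theta_j>t)\leq C\,(|v|+j)^Nt^{-N/2}.
\end{equation}
This controls the contribution to $S_t(v)$ of the event $\theta_1>t-1$.

Consider next the event $\theta_j\leq t-1<\theta_{j+1}$. Put $\beta_s=w_{\theta_j+s}-w_{\theta_j}$, for $0\leq s\leq1$. Let $m$ be the least integer that bounds all $|\la\tau_i,\beta_s\ra|$. Let $\hat w$ be the path obtained by excising $\beta$, that is,
$$\hat w_s=w_s\ \mbox{ for }s\leq\theta_j,\qquad\hat w_s=w_{s+1}-\beta_1\ \mbox{ for }s\geq\theta_j.$$
By the strong Markov property, $\hat w$ has the same law as $w$ and is independent of $\beta$. The law of $m$ does not depend on $j$ or $v$, and has finite moments of all orders.

On our event, $\hat w$ stays in $\CC-(j+1+m)\ol v$ until time $t-2$. Moreover, the integral of $\sV(w_s)$ over $[\theta_j,\theta_j+1]\subset[0,t]$ is at least $e^{j-m}$. By \eqref{eq theta}, the event contributes at most
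$$C\,t^{-N/2}\,\BE\bigl[\exp(-e^{j-m})\,(|v|+j+1+m)^N\bigr].$$
The sum of these terms over $j$ is at most $C\,t^{-N/2}(1+|v|)^N\,\BE(1+m)^{N+1}$.
\end{proof}

\subsection{Soft walls: the lower bound}

\begin{lem}\label{lem soft lower}
Fix $\eta>0$, $C_1>0$, a point $v\in\CC$, and a compact set $Q\subset\CC$ with nonempty interior. Then for $t\geq1$,
$$\BE_v\Bigl[\exp\Bigl(-C_1\int_0^t\sV_\eta(w_s)\,ds\Bigr);\ w_t\in Q\Bigr]\geq c\,t^{-d/2}.$$
\end{lem}

\begin{proof}
By \eqref{eq hard}, we have $p^\CC_t(v,w)\geq c\,t^{-d/2}$ for $w\in Q$. Condition the path to stay in $\CC$ and to end at $w$. By Jensen's inequality, it suffices to bound the conditional expectation of $\int_0^t\sV_\eta(w_s)\,ds$, uniformly in $t$ and $w\in Q$.

On $\CC$ we have $\sV_\eta\leq l$, which takes care of the first and last units of time. For $1\leq s\leq t/2$, the conditional density of $w_s$ at $y\in\CC$ is
$$\frac{p_s^\CC(v,y)\,p^\CC_{t-s}(y,w)}{p^\CC_t(v,w)}\leq C\,s^{-d/2}\varpi(y)^2e^{-|y|^2/8s},$$
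again by \eqref{eq hard}. Now $\varpi(y)^2\leq C\la\tau_i,y\ra^2|y|^{2N-2}$. Integrating separately along $\tau_i$ and its orthogonal complement gives
$$\int_\CC e^{-\eta\la\tau_i,y\ra}\varpi(y)^2e^{-|y|^2/8s}\,dy\leq C\,s^{N-1+(r-1)/2}=C\,s^{(d-3)/2}.$$
So the conditional expectation of $\sV_\eta(w_s)$ is at most $Cs^{-3/2}$. In the same way, it is at most $C(t-s)^{-3/2}$ for $t/2\leq s\leq t-1$. These bounds are integrable.
\end{proof}

\part{Proofs--B}

We now feed the estimates of Part~3 into Lemma~\ref{lem duality}. In \secref{sect upper} the test function is a Gaussian, and in \secref{sect lower} it is a rational function. Corollary~\ref{cor formula} is deduced in \secref{sect formula}. We keep the notation of \secref{sect return}.

\section{The upper bound}\label{sect upper}

We prove Proposition~\ref{prop upper}. Put $\eps=1/b$.

\subsection{The dual process}

By \eqref{eq D} and the choices of \secref{sect choice}, there are nonzero functions $T_i\in\CP_{\kappa_i}$ with
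$$T_i\leq D(R_{2i-1},R_{2i}),\qquad1\leq i\leq l.$$
Let $\zeta_t=(v_t,z_t)$ be the process on $\fa_X\times\BR^l_+$ in which $v_0=0$ and
$$z_{i,t}=\int_0^te^{-\la\tau_i,v_s\ra}\,ds.$$
Its generator is $\CG=\CL+\sum_ie^{-\la\tau_i,v\ra}\partial_{z_i}$. Define $f=e^{-\psi}$, where
$$\psi(v,z,\cdot)=\eps\sum_je^{-\la\mu_j,v\ra}R_j+\eps^2\sum_iz_i\,e^{-\la\kappa_i,v\ra}T_i.$$

For fixed $z$, apply Proposition~\ref{prop identity} to the family formed by the $R_j$ and the $T_i$. All second derivatives of the exponential are nonnegative, and so are all the terms $D$. Keeping only the pairs $(R_{2i-1},R_{2i})$, we obtain
$$(\CL-\Delta)f\geq\eps^2\sum_ie^{-\la\mu_{2i-1}+\mu_{2i},v\ra}T_i\,f=-\sum_ie^{-\la\tau_i,v\ra}\partial_{z_i}f.$$
In other words, $\Delta f\leq\CG f$. The functions $\CL f$ and $\Delta f$ are bounded by $C(\psi+\psi^2)e^{-\psi}$, and the same inequality then bounds $\CG f$. So Lemma~\ref{lem duality} applies, and gives
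\begin{equation}\label{eq dual upper}
\BP\bigl(R(x_t)\leq b\bigr)\leq e\,\BE\,e^{-\eps R(x_t)}\leq e\,\BE\,e^{-\psi(v_t,z_t,x)}.
\end{equation}
Note that on the right, the point of $X$ is the fixed point $x$.

\subsection{Estimate of the dual expectation}

Choose $c_0\in(0,1]$ below all the positive numbers $R_j(x)$ and $T_i(x)$. Choose $C_0\geq\max_i|\kappa_i|$, and set $\vartheta(w)=c_0\eps^2e^{-C_0|w|}$. Then
$$\psi(v_t,z_t,x)\geq c_0\eps\sum_je^{-\la\mu_j,v_t\ra}+\vartheta(v_t)\int_0^t\sV(v_s)\,ds.$$
Apply \eqref{eq Girsanov} and condition on the endpoint $w$. The potential $\vartheta(w)\sV$ is the translate $\sV(\,\cdot+u)$, where $u=-\log\vartheta(w)\,\ol v$. Thus the last expectation in \eqref{eq dual upper} is at most
$$e^{-|\rho_X|^2t}\int_{\fa_X}e^{-\la\rho_X,w\ra}\exp\Bigl(-c_0\eps\sum_je^{-\la\mu_j,w\ra}\Bigr)\,q_t(u,w+u)\,dw.$$
By Lemma~\ref{lem soft upper}, we have $q_t(u,w+u)\leq C\,t^{-d/2}(1+|w|+\log b)^{2N}$.

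Let $m(w)=\max(0,\max_j\la-\mu_j,w\ra)$. If $w\neq0$ and $m(w)=0$, then $\la\rho_X,w\ra>0$, by the first property in \secref{sect choice}. By compactness of the unit sphere, there is $A_0>0$ such that
$$\la\rho_X,w\ra+A_0\,m(w)\geq c|w|,\qquad w\in\fa_X.$$
On the other hand, since $e^{-y}\leq Cy^{-A_0}$ and $b\geq1$,
$$\exp\Bigl(-c_0\eps\sum_je^{-\la\mu_j,w\ra}\Bigr)\leq C\,b^{A_0}e^{-A_0m(w)}.$$
The expectation is therefore at most
$$C\,\se(t)\,b^{A_0}\int e^{-c|w|}(1+|w|+\log b)^{2N}\,dw\leq C\,b^{A_0+1}\se(t).$$
This proves the proposition. \qed

\section{The lower bound}\label{sect lower}

We prove Proposition~\ref{prop lower}.

\subsection{Generators}

Choose a finitely generated $G$-stable subalgebra $\CA\subset\BC[X]$ such that $X$ is open in $\operatorname{Spec}\CA$. We may assume that $\CA$ contains the coordinates of the maps defining $R_1,\ldots,R_n$. The algebra $\CA^U$ is finitely generated~\cite[Appendix D]{Ti}. Choose irreducible submodules $E_1,\ldots,E_m\subset\CA$, of highest weights $\nu_1,\ldots,\nu_m$, whose highest weight vectors $f_j$ generate $\CA^U$. Then the $E_j$ generate $\CA$. After enlarging the family, we may assume that $E_1$ lies in the ideal of $\operatorname{Spec}\CA\setminus X$.

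Let $Q_j\in\CP_{\nu_j}$ be the squared norm of the evaluation map $X\to E_j^*$. In this section, the functions
$$y_j=e^{-\la\nu_j,v\ra}Q_j,\qquad D_{jk}=e^{-\la\nu_j+\nu_k,v\ra}D(Q_j,Q_k)$$
refer to this family.

\begin{lem}\label{lem tails}
There are positive integers $p_j$ and a number $\eta>0$ such that
$$D_{jk}\leq C\,\sU(v)\,\Theta^{1/p_j+1/p_k}\quad\mbox{on }\fa_X\times X,$$
where $\Theta=1+\sum_jy_j^{p_j}$ and $\sU=\sV_\eta/(1+\sV_\eta)$.
\end{lem}

\begin{proof}
Consider a nonzero component $(Q_jQ_k)_\kappa=|F|^2$ with $\tau=\nu_j+\nu_k-\kappa\neq0$. If there is none, all $D_{jk}$ vanish and there is nothing to prove. The coordinates of $F$ span a submodule of $\CA$, isotypic of highest weight $\kappa$. Its highest weight vectors are linear combinations of monomials $\prod f_i^{e_i}$ with $\sum e_i\nu_i=\kappa$. Hence the submodule lies in a finite sum of the corresponding products $\prod E_i^{e_i}$. It follows that
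\begin{equation}\label{eq monomials}
e^{-\la\nu_j+\nu_k,v\ra}(Q_jQ_k)_\kappa\leq C\,e^{-\la\tau,v\ra}\sum_e\prod_iy_i^{e_i},
\end{equation}
with $e$ running over a finite set of exponents such that $\sum e_i\nu_i=\kappa$.

Choose an integer $e_0\geq1$ bounding $\sum_ie_i$, for all of the finitely many $j,k,\kappa,e$. Let $2\rho^\vee$ be the sum of the positive coroots, and set
$$d_i=\la\nu_i,2\rho^\vee\ra+1/e_0.$$
Since $\la\tau,2\rho^\vee\ra\geq2$, each exponent in \eqref{eq monomials} satisfies $\sum e_id_i\leq d_j+d_k$. The $d_i$ are positive rational numbers, so we may choose positive integers $p_i$ with $p_id_i$ independent of $i$. As $y_i\leq\Theta^{1/p_i}$ and $\Theta\geq1$, each monomial in \eqref{eq monomials} is at most $\Theta^{1/p_j+1/p_k}$.

By Theorem~\ref{thm Knop}, each of the finitely many tails $\tau$ is a nonzero combination of the $\tau_i$ with nonnegative coefficients. So for small $\eta$, we have $e^{-\la\tau,v\ra}\leq\sV_\eta(v)\leq(1+l)\,\sU(v)$ on $\CC$. This proves the lemma for $v\in\CC$. Outside $\CC$ we have $\sU\geq1/2$, and it is enough to use $D_{jk}\leq Cy_jy_k$.
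\end{proof}

\subsection{The test function}

Fix $v_0\in\CC$, and write $\Theta_0=\Theta(v_0,\cdot)$. Since the $E_j$ generate $\CA$, the function $R$ is bounded by a constant times a power of $\Theta_0$. So Proposition~\ref{prop upper} provides $A'\geq0$ such that $\BP(\Theta_0(x_t)\leq b)\leq C\,b^{A'}\se(t)$, for $b\geq1$. Put $M=A'+3$. Summing over dyadic values of $b$, we obtain
\begin{equation}\label{eq moment}
\BE\,\Theta_0(x_t)^{2-M}\leq C\,\se(t).
\end{equation}
Define
$$\Lambda=y_1\Theta^{-M}.$$
Then $0<\Lambda\leq1$. By Proposition~\ref{prop identity}, both $|\CL\Lambda|$ and $|\Delta\Lambda|$ are at most $C\Lambda$.

\begin{lem}\label{lem super}
There is a constant $C_1>0$ such that $(\CL-\Delta)\Lambda\leq C_1\,\sU\Lambda$.
\end{lem}

\begin{proof}
Regard $\Theta$ and $\Lambda$ as functions of the $y_j$. The first and second derivatives of $\Theta$ are nonnegative. Discarding the nonpositive terms in the second derivatives of $\Lambda$, we find
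$$\partial_j\partial_k\Lambda\leq M(M+1)\,y_1\Theta^{-M-2}\,\partial_j\Theta\,\partial_k\Theta\leq C\,\Lambda\,\Theta^{-1/p_j-1/p_k}.$$
Here we used $\partial_j\Theta\leq p_j\Theta^{1-1/p_j}$. Since $D_{jk}\geq0$, the assertion follows from Proposition~\ref{prop identity} and Lemma~\ref{lem tails}.
\end{proof}

Start $v_t$ at $v_0$, and let
$$z_t=\exp\Bigl(-C_1\int_0^t\sU(v_s)\,ds\Bigr).$$
The process $(v_t,z_t)$ on $\fa_X\times(0,1]$ has generator $\CG=\CL-C_1\sU z\partial_z$. By Lemma~\ref{lem super}, the function $f=z\Lambda$ satisfies $\Delta f\geq\CG f$. So Lemma~\ref{lem duality} gives
$$\BE\,\Lambda(v_0,x_t)\geq\BE\bigl[z_t\,\Lambda(v_t,x)\bigr].$$
Restrict the right hand side to paths ending in a fixed closed ball contained in $\CC$. On this ball, $\Lambda(\cdot,x)$ and $e^{-\la\rho_X,\cdot\ra}$ are bounded below. Since $\sU\leq\sV_\eta$, formula \eqref{eq Girsanov} and Lemma~\ref{lem soft lower} yield
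\begin{equation}\label{eq lower}
\BE\,\Lambda(v_0,x_t)\geq c\,\se(t).
\end{equation}

\subsection{Localization}

For $\eps>0$, consider the $K$-invariant set
$$\Omega=\{y_1(v_0,\cdot)\geq\eps,\ \Theta_0\leq1/\eps\}.$$
These inequalities define a compact subset of $\operatorname{Spec}\CA$. It lies in $X$, because $Q_1$ vanishes on the complement of $X$.

Outside $\Omega$, we have $\Lambda(v_0,\cdot)\leq\eps\,\Theta_0^{2-M}$. This is clear where $y_1<\eps$. Where $\Theta_0>1/\eps$, it follows from $y_1\leq\Theta_0$. On $\Omega$, we have $\Lambda\leq1$. Combining \eqref{eq moment} and \eqref{eq lower}, we conclude that
$$\BP(x_t\in\Omega)\geq(c-C\eps)\,\se(t).$$
Taking $\eps$ small proves the proposition. \qed

\section{Reductive stabilizers}\label{sect formula}

We prove Corollary~\ref{cor formula}. After conjugating $H$, we may assume that $K\cap H$ is a maximal compact subgroup of $H$, and that $\fa_H\subset\fa$. Let $x$ be the base point and $\Omega$ a tame set. Then $P_t\one_\Omega(x)$ is the integral over $gH\in\Omega$ of $\int_Hh_t(gh)\,dh$, where $g$ may be taken in a compact set.

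Multiplication by such a $g$ moves the Cartan projection of $h$ by a bounded amount. By \eqref{eq heat} and polar coordinates on $H$, it follows that for $t\geq1$,
$$c\,I(t/2)\leq t^{\dim G/2}e^{|\rho|^2t}P_t\one_\Omega(x)\leq C\,I(2t),$$
where
$$I(t)=\int_{\fa_H}e^{\delta(a)-|a|^2/t}\prod_{\alpha>0}(1+|\alpha(a)|)\prod_{\beta>0}(1-e^{-2|\beta(a)|})^2\,da.$$

Subdivide the root arrangement into simplicial cones. On each cone, $\delta$ and the functions $|\alpha|$ and $|\beta|$ are linear. Let $F$ be the face of the cone on which $\delta$ vanishes, and put
$$j(F)=\dim F+\#\{\alpha>0:\alpha|_F\neq0\}.$$
Write $s'$ for the simplicial coordinates along $F$, and $s''$ for the others, so that $\delta\leq-c|s''|$. Then the cone contributes at most $C\,t^{j(F)/2}$ to $I(t)$. The region where the coordinates of $s'$ lie in $[\sqrt t,2\sqrt t]$ and those of $s''$ lie in $[1,2]$ contributes at least $c\,t^{j(F)/2}$.

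Since $\delta\leq0$, it vanishes identically on the smallest face of the arrangement containing $F$. Conversely, each face of the arrangement on which $\delta$ vanishes contains a simplicial face with the same span. So the largest value of $j(F)$ is the maximum in the statement. We conclude that $\lambda=|\rho|^2$ and $k=\dim G-\max j(F)$. By Proposition~\ref{prop balanced} and Theorem~\ref{thm main}, we also have $k=\dim\check G_X$. \qed

\end{document}
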